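\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\e{\varepsilon}
\def\d{\delta}
\def\o{\omega}
\def\H{\mathcal H}
\def\L{\mathcal L}
\def\E{\mathcal E}
\def\R{\mathbb R}
\def\cR{\mathcal R}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\capa}{cap}

\title[Minimal hypersurfaces with square integrable curvature]{Limits of minimal hypersurfaces with square integrable curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parskip{5pt}

\begin{abstract}
We show that a varifold limit of embedded minimal hypersurfaces of an $(n+1)$-manifold, with locally bounded area and locally bounded $L^2$ norm of the second fundamental form, is smooth and embedded outside a closed set of zero $(n-2)$-dimensional Hausdorff measure. The limit may have any multiplicity.

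For $n\geq3$, regularity of this kind was available under hypotheses of stability type, or under an $L^p$ curvature bound with $p\geq n$.

Our proof rests on a capacity estimate for the projection of the steep part of a minimal hypersurface, which prevents the distance between its sheets from decaying.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a smooth Riemannian manifold of dimension $n+1$, and let $M_1,M_2,\ldots$ be properly embedded minimal hypersurfaces of $N$ whose second fundamental forms $A$ satisfy
\begin{equation}\label{bound}
\sup_j\int_{M_j\cap K}(1+|A|^2)\,d\H^n<\infty\qquad\mbox{for each compact }K\subset N.
\end{equation}
A subsequence converges to a stationary integral varifold $V$. Many sheets of $M_j$, joined by many small necks, may collapse onto a single sheet of $V$, and we ask how singular $V$ can be. The curvature term in \eqref{bound} is a natural one. In Euclidean space it is the Dirichlet energy of the Gauss map. In a closed manifold, given the area bound, it amounts to a lower bound for the total scalar curvature of $M_j$, and so to a genus bound if $n=2$.

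For $n=2$, the work of H.~I.~Choi and R.~Schoen (\cite{CS}), M.~Anderson (\cite{An1}) and B.~White (\cite{Wh}) shows that $V$ is a smooth embedded surface with multiplicity. The underlying curvature estimate extends to higher dimensions if $|A|^2$ is replaced by the scale invariant integrand $|A|^n$ (\cite{An2}), and J.~Hutchinson (\cite{Hu2}) developed a regularity theory for varifolds with $A\in L^p$, $p>n$. Below the exponent $n$, the known results use the second variation. The basic one is due to R.~Schoen and L.~Simon (\cite{SS}): \emph{a limit of stable embedded minimal hypersurfaces with bounded area is smooth outside a closed set of dimension at most $n-7$.} N.~Wickramasekera (\cite{Wi}) extended this to stable varifolds without classical singularities, and Y.~Tonegawa and Wickramasekera (\cite{TW}) to limits of stable phase interfaces. B.~Sharp (\cite{Sh}) treated bounded Morse index, and H.~Hong, H.~Li and G.~Wang (\cite{HLW}) treated $\d$-stability for $\d>(n-2)/n$. With no curvature hypothesis, a recent preprint of OpenAI (\cite{OAI}) bounds the dimension of the singular set of any stationary integral $n$-varifold in Euclidean space by $n-1$, which is optimal in that generality.

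To our knowledge it has been open, for every $n\geq3$, whether \eqref{bound} alone forces the singular set of $V$ to have codimension two, as an energy bound does for stationary harmonic maps (\cite{Ev,Be}). We prove (Theorem~\ref{compact}) that \emph{under \eqref{bound}, the support of $V$ is a smooth embedded minimal hypersurface outside a closed set of zero $\H^{n-2}$ measure.} The resulting class of singular hypersurfaces is compact. We also give a criterion for regularity at an individual point (Theorem~\ref{point}), and show that a component of higher multiplicity is stable if $|A|^2$ is uniformly integrable along the sequence (Theorem~\ref{mult}).

The difficulty in dimensions $n\geq3$ is that there is no curvature estimate and no sheeting theorem. A catenoid of neck size $\rho$ has $\int|A|^2=C\rho^{n-2}$, so a small curvature integral does not exclude necks. We therefore keep the necks and estimate their effect. We show that the set where the hypersurface is steep over a given hyperplane projects to a set whose \emph{Newtonian capacity} is controlled by $\int|A|^2$. Off this projection the hypersurface consists of ordered minimal graphs, as in \cite{SS}. The distance between the top and the bottom graph solves a linear elliptic equation there, and since the projection has small capacity it obeys a weak Harnack inequality. Hence it cannot decay linearly towards a point, as it would have to at a singularity. The step which excludes crossing hyperplanes is a version of the argument of \cite[Section~4]{TW} that disjoint, nearly straight sheets cannot form a junction. The use of the tilt as a Sobolev function is familiar from \cite{SS} and from C.~Bellettini's work \cite{Bel}. R.~Bamler and B.~Kleiner (\cite{BK}) used superharmonicity of a separation function to exclude multiplicity in mean curvature flow; see also \cite{HW}, which assumes an $L^n$ bound.

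Several constructions show how necks can accumulate. N.~Kapouleas and J.~Zou (\cite{KZ}) found embedded minimal hypersurfaces of $S^4$ which have arbitrarily many necks and converge to a doubled equator. C.~De~Lellis, J.~Hirsch, Z.~Lihn and L.~Spolaor (\cite{DHLS}) found, in smooth metrics, \emph{immersed} minimal hypersurfaces with infinitely many necks accumulating at a flat singular point, and asked whether such examples can be embedded. By Theorem~\ref{point}, an embedded example must have $\limsup_{r\to0}r^{2-n}\int_{B_r}|A|^2>0$ at that point.

\section{Hypotheses and the main results}

We assume $n\geq3$ throughout. The manifold $N$ has no boundary and need not be complete or orientable.

Geodesic balls are written $B_r(x)$ and balls of $\R^n$ are written $B^n_r(x')$, with the centre omitted if it is the origin. Points of $\R^{n+1}$ are $(x',z)$, and $\pi(x',z)=x'$. We write $\L^n$ for Lebesgue measure and $\o_n=\L^n(B_1^n)$. For an $n$-varifold $V$ (see \cite{Al,Si}), $\|V\|$ is the weight measure, $\spt V$ is its support, and
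\[
\theta_V(x,r)=\frac{\|V\|(B_r(x))}{\o_nr^n},\qquad \Theta(V,x)=\lim_{r\to0}\theta_V(x,r).
\]
The set $\reg V$ consists of the points of $\spt V$ near which $\spt V$ is a smooth embedded hypersurface, and $\sing V=\spt V\setminus\reg V$. The multiplicity one varifold of a hypersurface $\Sigma$ is $|\Sigma|$.

Let $\cR(N)$ be the class of varifolds $M$ with the following properties:
\begin{itemize}
\item[(A1)] $M$ is a stationary integral $n$-varifold in $N$.
\item[(A2)] $\sing M$ has locally finite $\H^{n-2}$ measure.
\item[(A3)] The measure $\nu_M(E)=\int_{E\cap\reg M}|A|^2\,d\|M\|$ is locally finite in $N$.
\end{itemize}
This class contains every properly embedded minimal hypersurface. By the constancy theorem, the multiplicity of $M$ is locally constant on $\reg M$.

\begin{thm}\label{compact}
Let $M_j\in\cR(N)$, and suppose that $\sup_j(\|M_j\|+\nu_{M_j})(K)<\infty$ for each compact $K\subset N$. Then a subsequence converges to a varifold $V\in\cR(N)$, and
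\[
\H^{n-2}(\sing V)=0.
\]
If also $\sup_j\int_K|A|^p\,d\|M_j\|<\infty$ for some $p\in(2,n]$ and each compact $K$, then $\H^{n-p}(\sing V)=0$.
\end{thm}

We call $(V,\nu)$ a \emph{limit pair} if there are $M_j\in\cR(N)$ with $M_j\to V$ as varifolds and $\nu_{M_j}\to\nu$ as Radon measures. In particular $(M,\nu_M)$ is a limit pair for each $M\in\cR(N)$.

\begin{thm}\label{point}
For each $\Lambda\geq1$ there is $\e_0=\e_0(n,\Lambda)>0$ such that, if $(V,\nu)$ is a limit pair, $x_0\in\spt V$, $\Theta(V,x_0)\leq\Lambda$ and
\[
\limsup_{r\to0}\,r^{2-n}\nu(B_r(x_0))<\e_0,
\]
then $x_0\in\reg V$.
\end{thm}

\begin{thm}\label{mult}
Let $M_j\to V$ be as in Theorem~\ref{compact}. Suppose that each $M_j$ has multiplicity one, and that for each compact $K$,
\begin{equation}\label{ui}
\lim_{t\to\infty}\ \sup_j\int_{K\cap\{|A|>t\}}|A|^2\,d\|M_j\|=0.
\end{equation}
If $\Sigma$ is a component of $\reg V$ of multiplicity at least two, with local unit normal $\mathbf n$, then
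\begin{equation}\label{stab}
\int_\Sigma\big(|A|^2+\Ric(\mathbf n,\mathbf n)\big)\phi^2\leq\int_\Sigma|\nabla\phi|^2\qquad\mbox{for all }\phi\in C^1_c(\Sigma).
\end{equation}
\end{thm}

Together these give a form of the Choi--Schoen theorem in every dimension.

\begin{cor}\label{cs}
Let $N$ be closed, and let $M_j$ be smooth closed embedded minimal hypersurfaces of bounded area whose total scalar curvatures are bounded below. Then a subsequence converges to a varifold $V$ with $\H^{n-2}(\sing V)=0$. If moreover $\Ric>0$ and $\int_{M_j}|A|^p$ is bounded for some $p>2$, then $V$ has multiplicity one and the convergence is smooth near $\reg V$.
\end{cor}

\noindent{\bf Remarks:} {\bf(1)} An $L^1$ bound does not suffice in Theorem~\ref{compact}. Products of $\R^{n-2}$ with shrinking copies of Scherk's singly periodic surface have locally bounded area and $\int|A|$, and they converge to two crossing hyperplanes.

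\noindent{\bf(2)} For $3\leq m\leq n$, let $\mathbf C$ be the $m$-dimensional cone over a Clifford hypersurface of $S^m$. Then $\mathbf C\times\R^{n-m}$ lies in $\cR(\R^{n+1})$, has $A\in L^p_{\rm loc}$ for all $p<m$, and has a singular set of dimension $n-m$. So the exponent $p=m$ cannot be lowered in the last assertion of Theorem~\ref{compact}. We do not know whether the dimension bound for $p=2$ can be improved to $n-3$, and we prove nothing for $1<p<2$.

We shall use the following standard facts.

\noindent{\bf(F1)} (\cite{Al,Si}.) For a stationary integral varifold, $e^{Cr}\theta_V(x,r)$ is nondecreasing in small $r$, locally uniformly in $x$. The density is upper semicontinuous, is at least $1$ on $\spt V$, and is an integer $\|V\|$-a.e. Stationary integral varifolds with locally bounded mass form a compact class, and their supports converge locally in Hausdorff distance. There is $\e_A(n)>0$ such that every point of $\spt V$ of density less than $1+\e_A$ is regular. Convergence to a smooth hypersurface with multiplicity one is smooth.

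\noindent{\bf(F2)} (\cite[\S3]{Si}.) If $\mu$ is a Radon measure and $\limsup_{r\to0}r^{-k}\mu(B_r(x))\geq t>0$ at each point of a compact set $S$, then $t\,\H^k(S)\leq C\mu(S)$.

\noindent{\bf(F3)} (\cite{SS}.) If $V$ is stationary, $q\in\{1,2\}$ and $S$ is compact with $\H^{n-q}(S)=0$, there are Lipschitz functions $0\leq\psi_k\leq1$ which vanish near $S$ and satisfy $\psi_k\to1$ a.e.\ and $\int|\nabla\psi_k|^q\,d\|V\|\to0$. Consequently, if $M\in\cR(N)$, then $\int\dv_MX\,d\|M\|=0$ for every bounded $C^1$ vector field $X$ along $\reg M$ which has integrable derivative and vanishes outside a compact subset of $N$.

\noindent{\bf(F4)} (\cite[Ch.~2]{AH}, \cite[Theorem~8.7]{Ma}.) For a finite measure $\mu$ on $\R^n$ or $\R^{n+1}$ put
\[
\E(\mu)=\iint|x-y|^{2-n}\,d\mu(x)\,d\mu(y).
\]
If $\E(\mu)<\infty$, then $\mu$ vanishes on compact sets of finite $\H^{n-2}$ measure. For compact $S\subset\R^n$, let $\capa S$ be the supremum of $1/\E(\mu)$ over probability measures on $S$. Up to a dimensional factor, $\capa S$ is the infimum of $\int|\nabla f|^2$ over those $f\in C_c^\infty(\R^n;[0,1])$ which equal $1$ near $S$.

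We close this section with the lower semicontinuity of curvature, which is due to Hutchinson (\cite{Hu1}).

\begin{lemma}\label{lsc}
If $M_j\in\cR(N)$, $M_j\to V$, $p>1$ and $O\subset N$ is open, then
\[
\int_{O\cap\reg V}|A|^p\,d\|V\|\leq\liminf_{j\to\infty}\int_O|A|^p\,d\|M_j\|.
\]
\end{lemma}

\begin{proof}
Let $P$ be the projection onto the tangent space, so that its tangential derivative satisfies $|\nabla P|^2=2|A|^2$. Let $T$ be a smooth $3$-tensor field with compact support in $O\setminus\sing V$. Apply (F3) to the vector field $X$ defined by $\langle X,v\rangle=\langle T(v),P\rangle$. This expresses $\int\langle\nabla P,T\rangle\,d\|M_j\|$ as the integral of a fixed continuous function on the Grassmann bundle. The same identity holds on $\reg V$. Hence $\int\langle\nabla P,T\rangle\,d\|M_j\|\to\int\langle\nabla P,T\rangle\,d\|V\|$, and the lemma follows by duality.
\end{proof}

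\section{Persistence of separation and the proof of the main theorem}\label{sec3}

Here we deduce Theorems~\ref{compact} and~\ref{point} from two propositions, whose proofs are deferred to Section~\ref{sec4}.

Fix $\Lambda\geq1$ and let $(V,\nu)$ be a limit pair. We say that $B_r(x)$ is \emph{$\e$-good} if the following hold:
\begin{itemize}
\item[(G1)] Normal coordinates at $x$ are defined on $B_{r/\e}(x)$, and after rescaling by $1/r$ the metric is $\e$-close in $C^3$ to the Euclidean metric on $B_{1/\e}$.
\item[(G2)] $1\leq\Theta(V,x)\leq\Lambda$, and $|\theta_V(x,s)-\Theta(V,x)|\leq\e$ for $0<s\leq r/\e$.
\item[(G3)] $\nu(B_{r/\e}(x))\leq\e r^{n-2}$.
\end{itemize}
These conditions are scale invariant. When we write that $B_1$ is good, we are using the coordinates in (G1).

\begin{prop}\label{flat}
Let $(V_i,\nu_i)$ be limit pairs, for metrics $g_i$, such that $B_1$ is $\e_i$-good and $\e_i\to0$. Then along a subsequence $V_i\to Q|P|$, where $P$ is a hyperplane through the origin and $Q=\lim\Theta(V_i,0)$ is a positive integer.
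\end{prop}

To measure how far apart the sheets are, fix a smooth nonincreasing function $\varphi\geq0$ on $[0,\infty)$ which is constant near $0$, vanishes on $[1,\infty)$, and has $\int_{\R^n}\varphi(|y|)\,dy=1$. Put
\[
\vartheta_V(x,\d)=\d^{-n}\int\varphi\Big(\frac{\dist(x,y)}{\d}\Big)\,d\|V\|(y).
\]
This is an average of density ratios, so $\vartheta_V(x,\d)\to\Theta(V,x)$ as $\d\to0$. Given an integer $Q$, let
\[
E_\d=\{x:\vartheta_V(x,\d)<Q-\tfrac12\}.
\]
If $V$ has $Q$ sheets, these are the points at which the sheets are spread over a distance at least of order $\d$.

\begin{prop}\label{persist}
For each $\beta>0$ there is $c=c(n,\Lambda,\beta)\in(0,1)$, and for each $\sigma>0$ there is then $\e=\e(n,\Lambda,\beta,\sigma)>0$, with the following property. Let $B_r(x)$ be $\e$-good, let $Q$ be the integer nearest to $\Theta(V,x)$, and let $0<\d\leq r$. If
\[
\|V\|(B_r(x)\cap E_\d)\geq\beta r^n,
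\]
then
\[
\d\leq r/2\qquad\mbox{and}\qquad\|V\|(B_r(x)\setminus E_{c\d})\leq\sigma r^n.
\]
\end{prop}

It is essential that $c$ does not depend on $\sigma$.

\begin{proof}[Proof of Theorem~\ref{point}]
We use the propositions with $\Lambda+1$ in place of $\Lambda$, and we first choose the constants.

Let $\beta_1=2^{-n}/(5\varphi(0))$. Choose $\e_1<\min\{\e_A,1/4\}$ so that Proposition~\ref{persist} holds with $\beta=\sigma=\beta_1$ and $\e=\e_1$. By Proposition~\ref{flat} we may also require that
\begin{equation}\label{lower}
\vartheta_V(x,t)\geq\tfrac{11}{12}\quad\mbox{if $B_{2t}(y)$ is $\e_1$-good and $x\in\spt V\cap B_t(y)$.}
\end{equation}
Next let $\beta_2=\o_n/2$, let $c$ be the corresponding constant, and put $\lambda=c/2$ and $\sigma_2=\o_n\lambda^n/4$. Choose $\e_2<1/4$ so that Proposition~\ref{persist} holds with $\beta_2,\sigma_2,\e_2$. By Proposition~\ref{flat} we may also require that the density at the centre of an $\e_2$-good ball differs from an integer by less than $\e_1/4$. Put $\e_0=\e_2^{n-1}$.

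Under the hypotheses of the theorem, $B_r(x_0)$ is $\e_2$-good for all small $r$. Thus $|\Theta(V,x_0)-Q|<\e_1/4$ for some integer $Q\geq1$. By monotonicity there are a neighbourhood $U$ of $x_0$ and $r_1>0$ such that $\theta_V(y,s)<Q+\e_1/2$ for $y\in U$ and $s\leq r_1$. Let
\[
K=\{y\in U:\Theta(V,y)\geq Q\}.
\]
Shrinking $U$ and $r_1$, we also have $\theta_V(y,s)>Q-\e_1/2$ for $y\in K$ and $s\leq r_1$. So all sufficiently small balls centred on $K$ satisfy (G1) and (G2) with $\e=\e_1$. Note that $\Theta=Q$ a.e.\ in $K$ and $\Theta\leq Q-1$ a.e.\ in $U\setminus K$.

\emph{Step 1. The restriction $V'$ of $V$ to $K$ is stationary in $U$.}

Let $\phi_t=\vartheta_{V'}(\cdot,t)$. On compact subsets of $U$ we have $|\nabla\phi_t|\leq C/t$, and by the differentiation theorem $\phi_t\to Q\mathbf 1_K$ $\|V\|$-a.e.\ as $t\to0$.

Fix a compact set $U'\subset U$ and a small $t$. Suppose that $x\in U'\cap\spt V$ and $\frac13\leq\phi_t(x)\leq\frac23$. Then
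\begin{equation}\label{Kbig}
\|V\|(B_t(x)\cap K)\geq\frac{t^n}{3\varphi(0)},
\end{equation}
so there is a point $y\in K\cap B_t(x)$. We claim that $B_{2t}(y)$ is not $\e_1$-good.

If it were, \eqref{lower} would give $\|V\|(B_t(x)\setminus K)\geq t^n/(4\varphi(0))$. Almost every point of $\spt V\cap U\setminus K$ lies in $E_\d$ for all small $\d$. Hence $\|V\|(B_{2t}(y)\cap E_\d)\geq\beta_1(2t)^n$ for all small $\d$, and Proposition~\ref{persist} gives
\[
\|V\|(B_{2t}(y)\setminus E_{c'\d})\leq\frac{t^n}{5\varphi(0)},
\]
where $c'$ is the constant belonging to $\beta_1$. But each point of $K$ lies outside $E_{c'\d}$ for all small $\d$. By Fatou's lemma this contradicts \eqref{Kbig}, and the claim follows.

Thus (G3) fails for $B_{2t}(y)$, and $\nu(B_{3t/\e_1}(x))>\e_1t^{n-2}$. A disjoint family of such balls has at most $Ct^{2-n}$ members, and the doubles of a maximal one cover all the points $x$ in question. Therefore
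\[
\|V\|\big(U'\cap\{\tfrac13\leq\phi_t\leq\tfrac23\}\big)\leq Ct^2.
\]
Let $\chi$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Then $\chi(\phi_t)\to\mathbf 1_K$ a.e., and $\int_{U'}|\nabla\chi(\phi_t)|\,d\|V\|\leq Ct$. For a $C^1$ vector field $X$ supported in $U'$, we insert $\chi(\phi_t)X$ in the first variation of $V$ and let $t\to0$. This gives $\d V'(X)=0$.

\emph{Step 2. The point $x_0$ lies in $\spt V'$.}

Otherwise $\Theta\leq Q-1$ a.e.\ in $B_r(x_0)$ for some small $r$. By (G2), $\|V\|(B_s(x_0))\geq\frac34\o_ns^n$ for all $s\leq r$. Hence there is $\d\in(0,r]$ with
\begin{equation}\label{ind}
\|V\|(B_r(x_0)\cap E_\d)\geq\beta_2r^n.
\end{equation}
Proposition~\ref{persist} gives $\d\leq r/2$ and
\[
\|V\|(B_{\lambda r}(x_0)\cap E_{c\d})\geq\tfrac34\o_n(\lambda r)^n-\sigma_2r^n=\beta_2(\lambda r)^n.
\]
So \eqref{ind} holds with $(\lambda r,c\d)$ in place of $(r,\d)$, and $c\d/(\lambda r)=2\d/r\leq1$. By induction $2^k\d/r\leq1$ for every $k$, which is absurd.

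\emph{Step 3. Conclusion.}

By Step 1, both $Q^{-1}V'$ and $V-V'$ are stationary integral varifolds in $U$. By Step 2, $\Theta(V',x_0)\geq Q$. Thus $V-V'$ has density less than $1$ at $x_0$, and so vanishes near $x_0$. It follows that near $x_0$, $Q^{-1}V$ is a stationary integral varifold, with density less than $1+\e_A$ at $x_0$. By (F1), $x_0\in\reg V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
Pass to a subsequence which defines a limit pair $(V,\nu)$. Let $S$ be a compact subset of $\sing V$. The density of $V$ is bounded on $S$, so Theorem~\ref{point} and (F2) give
\begin{equation}\label{meas}
\H^{n-2}(S)\leq C\nu(S)<\infty.
\end{equation}
By this and Lemma~\ref{lsc}, $V\in\cR(N)$. Hence $(V,\nu_V)$ is also a limit pair, and \eqref{meas} holds with $\nu_V$ in place of $\nu$. Since $\nu_V(S)=0$, we obtain $\H^{n-2}(S)=0$.

Under the $L^p$ bound, Lemma~\ref{lsc} shows that $\mu=|A|^p\|V\|$, restricted to $\reg V$, is a Radon measure on $N$. By H\"older's inequality,
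\[
r^{2-n}\nu_V(B_r(x))\leq C\big(r^{p-n}\mu(B_r(x))\big)^{2/p}
\]
for $x\in S$ and small $r$. Theorem~\ref{point} and (F2) now give $\H^{n-p}(S)\leq C\mu(S)=0$.
\end{proof}

\section{Graphs outside a set of small capacity}\label{sec4}

It remains to prove Propositions~\ref{flat} and~\ref{persist}, Theorem~\ref{mult} and Corollary~\ref{cs}. All of them depend on the next lemma. In coordinates $(x',z)$, let $s\in[0,\infty]$ denote the \emph{slope} of a hyperplane, that is, the tangent of its Euclidean angle with $\{z=0\}$.

\begin{lemma}\label{graphs}
Let $g_i$ be metrics on an open set $O\subset\R^{n+1}$ which converge in $C^3_{\rm loc}$ to a metric, and let $M_i\in\cR(O,g_i)$ converge to $V$. Let $D\subset\R^n$ be an open ball and $Z=D\times(-h,h)$. Assume that $\overline Z\subset O$ and that $\spt V$ does not meet $\overline D\times\{\pm h\}$. Suppose that for some $L>0$ and each compact $K\subset O$,
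\begin{equation}\label{steep}
\int_{K\cap\{s>L/2\}}(1+|A|^2)\,d\|M_i\|\to0.
\end{equation}
Then along a subsequence there are an integer $Q\geq0$, open sets $G_i\subset D$ and functions $\eta_i\in C^\infty(D;[0,1])$ such that:
\begin{itemize}
\item[(a)] In $G_i\times(-h,h)$, $M_i$ is the sum of the graphs of smooth functions $u_1\leq\dots\leq u_Q$ on $G_i$, depending on $i$, with $|\nabla u_k|<L$. The inequalities between the $u_k$ are strict if $M_i$ has multiplicity one.
\item[(b)] $\eta_i$ vanishes in a neighbourhood of $D\setminus G_i$, and $\eta_i\to1$ in $H^1(D)$.
\item[(c)] $\|M_i\|\big((D'\setminus G_i)\times(-h,h)\big)\to0$ for each $D'\subset\subset D$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T_i$ be the compact set of those points of $\spt M_i\cap\overline Z$ which are singular or have $s\geq L$, and let $S_i=\pi(T_i)$. We first show that
\begin{equation}\label{cap}
\capa S_i\to0.
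\end{equation}

Fix a compact neighbourhood $K\subset O$ of $\overline Z$. Constants below are independent of $i$. By monotonicity,
\begin{equation}\label{area}
\|M_i\|(K\cap B_t(x))\leq Ct^n\qquad\mbox{for all $x\in K$ and $t>0$.}
\end{equation}
On $\reg M_i$ put $f=\chi(s)$, where $\chi$ is smooth and nondecreasing, equals $0$ on $[0,L/2]$, and equals $1$ on $[L,\infty]$. Then
\[
F:=f+|\nabla f|\leq C(1+|A|)\mathbf 1_{\{s>L/2\}},
\]
so $\int_KF^2\,d\|M_i\|\to0$ by \eqref{steep}.

Let $x\in\reg M_i\cap\overline Z$ and $\varrho=\dist(x,\cdot)$. Put $X=\gamma(\varrho)\varrho^{1-n}\nabla\varrho$, where $\gamma$ is a fixed cut-off function, equal to $1$ near $0$, whose support is so small that $X$ is supported in $K$ and smooth away from $x$. As in the proof of the monotonicity formula, Hessian comparison gives $\dv_{M_i}X\geq-C\varrho^{2-n}$. We apply the divergence theorem to $fX$ outside $B_t(x)$, which is legitimate by (F3), and let $t\to0$. The result is
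\begin{equation}\label{pot}
f(x)\leq C\int_K|x-y|^{1-n}F(y)\,d\|M_i\|(y).
\end{equation}
Since $n\geq3$, a dyadic decomposition and \eqref{area} give
\[
\int_K|x-y|^{1-n}|\tilde x-y|^{1-n}\,d\|M_i\|(y)\leq C|x-\tilde x|^{2-n}.
\]
Integrating \eqref{pot} and using the Cauchy--Schwarz inequality, we find that for every finite measure $\mu$ carried by $\reg M_i\cap\overline Z$,
\begin{equation}\label{dual}
\int f\,d\mu\leq C\Big(\int_KF^2\,d\|M_i\|\Big)^{1/2}\E(\mu)^{1/2}.
\end{equation}

Now let $\mu'$ be a probability measure on $S_i$ with $\E(\mu')<\infty$. By (A2) and (F4), it gives no mass to $\pi(\sing M_i\cap\overline Z)$. Let $\mu$ be the image of $\mu'$ under the Borel map which sends $x'\in S_i$ to the lowest point of $T_i$ above it. Then $\mu$ is carried by $\reg M_i$, and $f=1$ $\mu$-a.e. Moreover $\E(\mu)\leq\E(\mu')$, because $\pi$ does not increase distances. So \eqref{dual} gives $1/\E(\mu')\leq C\int_KF^2\,d\|M_i\|$, and \eqref{cap} follows.

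By (F4) and the Sobolev inequality, there are smooth functions $0\leq\eta_i^0\leq1$ which vanish near $S_i$ and tend to $1$ in $H^1(D)$. For large $i$, $\spt M_i$ does not meet $\overline D\times\{\pm h\}$. Over $D\setminus S_i$, the restriction of $\pi$ to $\spt M_i\cap Z$ is therefore a proper local diffeomorphism. Its number of sheets $q_i$, counted with multiplicity, is locally constant. Since $\reg M_i$ is embedded, ordering the sheets by height represents them as smooth graphs over each component of $D\setminus S_i$.

Choose an integer $Q_i$ such that each of $\{q_i<Q_i\}$ and $\{q_i>Q_i\}$ has measure at most $\frac12\L^n(D)$. As $\int q_i\leq C$, we can take $Q_i$ bounded, and so equal to some $Q$ along a subsequence. The function $\eta_i^0\mathbf 1_{\{q_i<Q\}}$ is smooth, its gradient is bounded by $|\nabla\eta_i^0|$, and it vanishes on at least half of $D$. By the Poincar\'e inequality it tends to $0$ in $H^1(D)$. The same is true of $\eta_i^0\mathbf 1_{\{q_i>Q\}}$. Thus (a) and (b) hold with $G_i=\{q_i=Q\}$ and $\eta_i=\eta_i^0\mathbf 1_{G_i}$.

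Finally, let $\mu_i$ be the image under $\pi$ of the restriction of $\|M_i\|$ to $Z$. Covering a column of radius $t\leq1$ by $C/t$ balls, we see from \eqref{area} that $\mu_i(B^n_t(x'))\leq Ct^{n-1}$. Hence $\E(\mu_i)\leq C$. For nonnegative $\zeta\in C_c^\infty(D)$, the analogue of \eqref{dual} on $\R^n$ gives
\[
\int\zeta(1-\eta_i)\,d\mu_i\leq C\|\zeta(1-\eta_i)\|_{H^1}\,\E(\mu_i)^{1/2}\to0.
\]
This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
By (G2) and monotonicity, a subsequence of $V_i$ converges to a stationary integral cone $\mathbf C$ in $\R^{n+1}$, with $\Theta(\mathbf C,0)=\lim\Theta(V_i,0)$. By (G3) and the definition of a limit pair, we can choose $M_i$ satisfying (A1)--(A3), on balls which exhaust $\R^{n+1}$, such that
\begin{equation}\label{approx}
M_i\to\mathbf C,\qquad\nu_{M_i}\to0\quad\mbox{locally.}
\end{equation}

Let $\chi$ be a smooth function on the Grassmannian of hyperplanes. Along $M_i$ we have $|\nabla\chi(T_xM_i)|\leq C(|A|+\e_i)$. Applying (F3) to $\chi(T_xM_i)X$ and passing to the limit, we get
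\[
\int\chi(T)\dv_TX\,d\mathbf C(x,T)=0\qquad\mbox{for all }X\in C^1_c(\R^{n+1};\R^{n+1}).
\]
This identity extends to bounded Borel functions $\chi$. So for each Borel set $Y$ of hyperplanes, the part of $\mathbf C$ with tangent plane in $Y$ is a stationary integral cone. Its mass in $B_1$ is either $0$ or at least $\o_n$. It follows that only finitely many tangent planes $P_1,\dots,P_m$ occur. Since $x\in T_x\mathbf C$ a.e., the constancy theorem gives $\mathbf C=\sum q_a|P_a|$ with positive integers $q_a$.

After a rotation, each $P_a$ is the graph of a linear function $\ell_a$. Apply Lemma~\ref{graphs} with $D=B^n_1$ and $h=L>2\max_a|\nabla\ell_a|$; condition \eqref{steep} holds by \eqref{approx}. The functions $\eta_iu_k$ and $\eta_i\nabla u_k$ are bounded, and
\[
|\nabla(\eta_i\nabla u_k)|\leq C|\nabla\eta_i|+C\eta_i(|A|+\e_i)\to0\quad\mbox{in }L^2(D).
\]
So along a subsequence the $\eta_iu_k$ converge in $L^2(D)$ to affine functions $v_1\leq\dots\leq v_Q$. The graph of each $v_k$ lies in $\spt\mathbf C$, and by (c) these graphs carry all the mass of $\mathbf C$ in $Z$. Hence $\{v_k\}=\{\ell_a\}$. Linear functions which are ordered on $B^n_1$ coincide, so $m=1$.
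\end{proof}

We next record the equation for the \emph{gap} $d=u_Q-u_1$ in Lemma~\ref{graphs}. Let $\mathcal A(x',z,p)$ be the area integrand for graphs in the metric $g_i$. Subtracting the Euler--Lagrange equations of $u_Q$ and $u_1$ gives
\begin{equation}\label{gap}
\int(a\nabla d+d\,b)\cdot\nabla\psi+(b\cdot\nabla d+\kappa d)\psi=0\qquad\mbox{for all }\psi\in C^1_c(G_i).
\end{equation}
Here $a$, $b$ and $\kappa$ are the averages over $\tau\in[0,1]$ of $\mathcal A_{pp}$, $\mathcal A_{pz}$ and $\mathcal A_{zz}$ at the point $(x',u_1+\tau d,\nabla u_1+\tau\nabla d)$.

For the next two lemmas we work in the following setting:
\begin{itemize}
\item[$(\ast)$] The metrics $g_i$ tend to the Euclidean metric in $C^3_{\rm loc}$, and \eqref{approx} holds with $\mathbf C=Q|\{z=0\}|$, $Q\geq1$.
\end{itemize}
Then \eqref{steep} holds for every $L>0$. We apply Lemma~\ref{graphs} with $D=B^n_4$ and $h=1$. By (a), (c) and the convergence of mass, the integer in that lemma is $Q$. After a diagonal argument we may assume that (a)--(c) hold with $L=L_i\to0$. In particular $a\to I$, $b\to0$ and $\kappa\to0$ uniformly.

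\begin{lemma}\label{harnack}
In the setting $(\ast)$, let $\rho_i>0$ be arbitrary. Suppose that $\L^n(B^n_1\cap\{d>\rho_i\})\geq m>0$ for all $i$. Then along a subsequence
\[
\L^n\big(B^n_1\setminus\{d\geq c_1\rho_i\}\big)\to0,\qquad\mbox{where }c_1=\frac{m}{2^{n+2}\o_n}.
\]
\end{lemma}

\begin{proof}
Put $t=d/\rho_i$ and $w=t/(1+t)$. The function $t$ solves \eqref{gap}. Take $\psi=\phi(1+t)^{-2}$, with $0\leq\phi\in C^1_c(G_i)$. Since $\nabla w=(1+t)^{-2}\nabla t$, we obtain
\[
\int a\nabla w\cdot\nabla\phi=2\int\phi(1+t)\,a\nabla w\cdot\nabla w-\int\Big(\frac{t\,(b\cdot\nabla\phi+\kappa\phi)}{(1+t)^2}+(1-2w)\phi\,b\cdot\nabla w\Big).
\]
For large $i$ this implies
\begin{equation}\label{super}
\int a\nabla w\cdot\nabla\phi\geq\int\phi|\nabla w|^2-o(1)\int(\phi+|\nabla\phi|).
\end{equation}
Let $0\leq\zeta\in C^\infty_c(D)$. The choice $\phi=\zeta^2\eta_i^2$ shows that $\int\zeta^2\eta_i^2|\nabla w|^2$ is bounded. So a subsequence of $\eta_i^2w$ converges, weakly in $H^1_{\rm loc}(D)$ and strongly in $L^2(D)$, to a function $W\geq0$.

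Now choose $\phi=\zeta\eta_i^2$ in \eqref{super}. As $\nabla\eta_i\to0$ in $L^2$, the terms containing $\nabla\eta_i$ tend to zero, and we get $\int\nabla W\cdot\nabla\zeta\geq0$. Thus $W$ is superharmonic in $D$.

By hypothesis $\int_{B^n_1}W\geq m/2$. For a.e.\ $x'\in B^n_1$, the mean value inequality on $B^n_2(x')$ gives $W(x')\geq2c_1$. Since $t\geq\eta_i^2w$ on $G_i$ and $\L^n(D\setminus G_i)\to0$, the lemma follows.
\end{proof}

To compare the gap with $\vartheta$, put $\Psi(\tau)=\int_{\R^n}\varphi\big(\sqrt{|y|^2+\tau^2}\,\big)\,dy$. This function is continuous and nonincreasing on $[0,\infty)$, with $\Psi(0)=1$ and $\Psi=0$ on $[1,\infty)$.

\begin{lemma}\label{compare}
In the setting $(\ast)$, let $0<\rho_i\to0$. There are sets $Y_i\subset B^n_1\cap G_i$ with $\L^n(B^n_1\setminus Y_i)\to0$ such that, uniformly for $x'\in Y_i$ and $1\leq k\leq Q$,
\[
\vartheta_{M_i}\big((x',u_k(x')),\rho_i\big)=\sum_{l=1}^Q\Psi\Big(\frac{|u_l(x')-u_k(x')|}{\rho_i}\Big)+o(1).
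\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_i$, and define
\[
\rho^ne_i(x')=\int_{B^n_{2\rho}}\int_0^1|v|\,|\nabla\eta_i|(x'+\tau v)\,d\tau\,dv+\|M_i\|\big((B^n_{2\rho}(x')\setminus G_i)\times(-1,1)\big).
\]
By Fubini's theorem, (b) and (c), $e_i\to0$ in $L^1(B^n_1)$. So there are sets $Y_i\subset B^n_1$ with $\L^n(B^n_1\setminus Y_i)\to0$ on which $\eta_i>1/2$ and $e_i\to0$ uniformly.

Let $x'\in Y_i$. If the segment from $x'$ to $x'+v$ leaves $G_i$, then $\eta_i$ vanishes somewhere on it, and the inner integral above is at least $1/2$. Hence the points $y'\in B^n_{2\rho}(x')$ for which the segment $[x',y']$ is not contained in $G_i$ form a set of measure $o(\rho^n)$. By (a) and the second term of $e_i$, the mass of $M_i$ in $Z$ over this set is also $o(\rho^n)$.

Over every other point $y'\in B^n_{2\rho}(x')$, $M_i$ consists of the $Q$ graphs, and $|u_l(y')-u_l(x')|\leq2L_i\rho=o(\rho)$. Their area elements tend to $1$ uniformly, and $g_i$ tends to the Euclidean metric. Inserting this in the definition of $\vartheta$ gives the formula.
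\end{proof}

\begin{proof}[Proof of Proposition~\ref{persist}]
Choose $\alpha=\alpha(n,\Lambda)\in(0,1)$ with $\Psi(\alpha)\geq1-1/(4\Lambda)$. Let $c_1$ be the constant of Lemma~\ref{harnack} for $m=\beta/(5\Lambda)$, and put $c=\frac12\min\{c_1\alpha,1\}$.

Suppose that the proposition fails for this $c$ and some $\sigma>0$. Then there are counterexamples $(V_i,\nu_i,\d_i)$ with $r=1$ for which $B_1$ is $\e_i$-good and $\e_i\to0$. By Proposition~\ref{flat} we may assume that $V_i\to Q|\{z=0\}|$, with $Q\leq\Lambda$.

If $\d_i$ stayed away from zero along a subsequence, then $\vartheta_{V_i}(\cdot,\d_i)$ would tend to $Q$ uniformly on $\spt V_i\cap B_1$, and $E_{\d_i}$ would carry no mass in $B_1$. Hence $\d_i\to0$. So for large $i$ it is the second conclusion that fails, and $\|V_i\|(B_1\setminus E_{c\d_i})>\sigma$.

For fixed $\d$, varifold convergence implies locally uniform convergence of $\vartheta(\cdot,\d)$. It also implies lower semicontinuity of the mass of open sets. We can therefore choose approximations $M_i$ of $V_i$ which satisfy $(\ast)$ and
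\begin{align}
\|M_i\|\big(B_1\cap\{\vartheta_{M_i}(\cdot,\d_i)<Q-\tfrac13\}\big)&\geq\beta/2,\label{one}\\
\|M_i\|\big(B_1\cap\{\vartheta_{M_i}(\cdot,c\d_i)>Q-\tfrac23\}\big)&\geq\sigma/2.\label{two}
\end{align}
For large $i$, the mass of $M_i$ in $Z$ over any measurable set $Y\subset G_i$ is at most $2Q\L^n(Y)$. In view of (c), the mass over a subset of $B^n_1$ whose measure tends to zero also tends to zero.

Apply Lemma~\ref{compare} with $\rho_i=\d_i$. If $x'\in Y_i$ and $d(x')\leq\alpha\d_i$, then $\vartheta_{M_i}(\cdot,\d_i)\geq Q-\frac14-o(1)$ at each of the points $(x',u_k(x'))$. So \eqref{one} yields, for large $i$,
\[
\L^n(B^n_1\cap\{d>\alpha\d_i\})\geq\frac{\beta}{5\Lambda}.
\]
By Lemma~\ref{harnack}, along a subsequence, $d\geq2c\d_i$ on $B^n_1$ outside a set whose measure tends to zero.

Now apply Lemma~\ref{compare} with $\rho_i=c\d_i$. Where $d\geq2c\d_i$, each $u_k$ differs from $u_1$ or from $u_Q$ by at least $c\d_i$, so one term of the sum vanishes. Thus $\vartheta_{M_i}(\cdot,c\d_i)\leq Q-1+o(1)$ on $\spt M_i\cap B_1$, outside a set whose mass tends to zero. This contradicts \eqref{two}.
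\end{proof}

This completes the proofs of Theorems~\ref{compact} and~\ref{point}.

\begin{proof}[Proof of Theorem~\ref{mult}]
Let $Q\geq2$ be the multiplicity of $\Sigma$, and fix $\phi\in C^1_c(\Sigma)$. Cover $\spt\phi$ by finitely many coordinate balls $D'_a\subset\subset D_a$ of $\Sigma$. Choose them, and $h>0$, so that Fermi coordinates are defined near $\overline{D_a}\times[-h,h]$ and $\spt V=\{z=0\}$ there.

In these coordinates, varifold convergence and \eqref{ui} give \eqref{steep} for every $L>0$. Lemma~\ref{graphs} and a diagonal argument provide $G_{a,j}$ and $\eta_{a,j}$, with $Q$ graphs whose heights and slopes tend to zero uniformly. Choose $\zeta_a\in C^\infty_c(D_a;[0,1])$ equal to $1$ on $D'_a$, and put
\[
\psi_j=\phi\prod_a\big(1-\zeta_a(1-\eta_{a,j})\big).
\]
Then $\psi_j\to\phi$ in $H^1(\Sigma)$, and $\psi_j$ has compact support in $G_j=\bigcup_aG_{a,j}$.

On $G_j$ the gap $d$ is positive, since $M_j$ has multiplicity one. Neither $d$ nor the coefficients in \eqref{gap} depend on the choice of normal. So \eqref{gap} holds on all of $G_j$, with $\mathcal A$ taken relative to the volume element of $\Sigma$. By the second variation formula, as $j\to\infty$,
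\[
a\to I,\qquad b\to0,\qquad\kappa\to-\big(|A|^2+\Ric(\mathbf n,\mathbf n)\big)
\]
uniformly on $G_j\cap\spt\phi$. Taking $\psi=\psi_j^2/d$ in \eqref{gap} gives
\[
-\int\kappa\psi_j^2=\int\big(2\psi_j\,a\nabla\log d\cdot\nabla\psi_j-\psi_j^2\,a\nabla\log d\cdot\nabla\log d+2\psi_j\,b\cdot\nabla\psi_j\big).
\]
The right side is at most $\int(a\nabla\psi_j\cdot\nabla\psi_j+2\psi_j\,b\cdot\nabla\psi_j)$. Letting $j\to\infty$ we obtain \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cs}]
By the Gauss equation, the scalar curvatures satisfy $R_{M_j}=R_N-2\Ric(\mathbf n,\mathbf n)-|A|^2$. So \eqref{bound} holds, and Theorem~\ref{compact} gives the first assertion.

An $L^p$ bound with $p>2$ implies \eqref{ui}. If a component $\Sigma$ of $\reg V$ had multiplicity at least two, we could insert in \eqref{stab} the functions $\psi_k$ of (F3), with $q=2$ and $S=\sing V$. In the limit this gives $\int_\Sigma\Ric(\mathbf n,\mathbf n)\leq0$, which is impossible when $\Ric>0$. Hence $V$ has multiplicity one, and by (F1) the convergence is smooth near $\reg V$.
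\end{proof}

\end{document}
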